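# Effective birationality for jet differentials on varieties of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ there are integers $k$ and $m$, depending only on $n$, such that for every smooth complex projective $n$-fold $X$ of general type, the linear system $|\mathcal O_{X_k}(m)|$ defines a birational map of the Demailly–Semple tower $X_k$. Thus the first alternative in Diverio's dichotomy for surfaces holds in every dimension, with bounded weight. It also follows that the order and the weight in Demailly's existence theorem can be chosen independently of the variety.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $n\ge2$. Write $E^{GG}_{k,m}$ for the bundle of Green–Griffiths jet differentials of order $k$ and weight $m$, and $E_{k,m}$ for the subbundle of invariant ones. On the Demailly–Semple tower one has $H^0(X_k,\mathcal O_{X_k}(m))=H^0(X,E_{k,m})$ [Dem97].

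### Previous results

Diverio [Div, Theorem 1.2] proved a dichotomy. Either there is a single $k_0$ such that $\mathcal O_{X_{k_0}}(1)$ is big for all surfaces of general type, or bigness holds at some order under a Chern number inequality.

The strongest general result since then is due to Demailly [Dem11, Dem12]: every variety of general type carries many jet differentials vanishing on an ample divisor, for $m\gg k\gg1$. Merker [Mer] had treated hypersurfaces. Cadorel [Cad] gave an algebraic proof of the general case, valid in all characteristics. In the theorems of Demailly and Cadorel, $k$ and $m$ depend on $X$.

A uniform order can be deduced from known results in two cases.

- For surfaces, it follows from the computation of Green and Griffiths [GG], Bogomolov's vanishing theorem and Noether's inequality.
- For manifolds with $K_X$ ample, it follows from the effective estimates in [Dem12], because a bounded multiple of $K_X$ is very ample.

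Neither argument covers varieties of general type of dimension $n\ge3$, whose canonical models have singularities of unbounded index. I know of no earlier uniform bound for the order in any dimension $n\geq 3$.

### The new result

**Theorem.** *For every $n\ge2$ there are integers $r=r(n)$ and $k_0(n)$, and for every $k\ge k_0(n)$ there are integers $m_0(n,k)$ and $m_1(n,k)$, with the following property. Let $X$ be any smooth projective $n$-fold of general type, and let $H$ be the moving part of $|rK_X|$. Then $|H|$ is birational, and:*

*(a) for every $m\ge m_0$,*
$$H^0\Big(X,\;E^{GG}_{k,m}\otimes\mathcal O_X\big(-\big\lfloor \tfrac{m\log k}{2rnk}\big\rfloor H\big)\Big)\ne0;$$

*(b) $H^0(X,E_{k,m_1}\otimes\mathcal O_X(-H))\ne0$, and $|\mathcal O_{X_k}(m_1)|$ defines a birational map of $X_k$. In particular, $\mathcal O_{X_k}(1)$ is big.*

By the fundamental vanishing theorem [Dem97], all entire curves in an $n$-fold of general type therefore satisfy a common nontrivial algebraic differential equation of order at most $k_0(n)$.

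Part (b) is an analogue for jets of the theorem of Hacon–McKernan, Takayama and Tsuji [HM, Tak, Tsu], which we use: *there is $r_0(n)$ such that $|aK_X|$ is birational for all $a\ge r_0$ and all smooth $n$-folds of general type.* We do not compute numerical values for our constants.

### Method

We use no Morse inequalities. To a transcendence basis $w$ of $\mathbb C(X)$ we attach an explicit space $V_w$ of rational jet differentials, built from the derivatives of the $\log w_i$. In §§3–4 we find boundedly many $w$, of bounded degree, such that every prime divisor is well adapted to one of them. In §5 we show that the spaces $V_w$ almost coincide. A suitable element of their intersection gives the required differential.

The concentration phenomenon of Lemma 5.1 is Demailly's [Dem11]; see [Cad] for its formulation on simplices.

## 2. Functions of bounded degree

Put $F=\mathbb C(X)$ and $r=2+(n+1)r_0$. Global jet differentials are birational invariants, so we may assume that the moving part of $|rK_X|$ is free. Let $H$ be a general member of it. Choose $0\ne\sigma\in H^0(rK_X)$ vanishing on $H$, and put
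$$d=H^n,\qquad L(a)=H^0(X,\mathcal O(aH))\subset F.$$

A *model* is a smooth projective variety with a birational morphism to $X$. We omit pullbacks and write $K$ for canonical divisors. We regard $H^0(sK+N)$ as a space of rational $s$-canonical forms. For $s\ge0$ it is unchanged on higher models. "KV" means Kawamata–Viehweg vanishing.

A *chart* is a transcendence basis $w=(w_1,\dots,w_n)$ of $F/\mathbb C$. Put $dw=dw_1\wedge\dots\wedge dw_n$ and $d\log w=dw/(w_1\cdots w_n)$. Fix general $x_1,\dots,x_n\in L(1)$. They define a morphism $X\to\mathbb P^n$ of degree $d$.

The first lemma is the algebraic form of Skoda's division theorem, as in [EL].

**Lemma 2.1.** *On a smooth projective variety, let $A$ be nef and big, and let $M$ be generated by sections $s_1,\dots,s_p$. Then*
$$H^0(K+A+pM)=\sum_i s_i\,H^0(K+A+(p-1)M).$$

*Proof.* Twist the exact Koszul complex of the $s_i$ by $K+A+pM$. By KV, no term has higher cohomology. ∎

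**Lemma 2.2.** *Let $A$ be a free divisor on a model, defining a birational morphism. If $E$ is a prime divisor with $A^{n-1}\cdot E>0$, then $K+(n+2)A$ separates $1$-jets at a general point $p\in E$.*

*Proof.* No curve through $p$ is contracted. So $A-E_p$ is nef on the blow-up of $p$, where $E_p$ is the exceptional divisor. Apply KV to $A+(n+1)(A-E_p)$. ∎

We also need the Ohsawa–Takegoshi–Manivel theorem in the following form [Man], [DHP, §4]. Let $Z$ be a projective manifold and $A$ a line bundle with a smooth semipositive metric. Let $s$ be a section of $A$ with $|s|\le1$ and smooth zero divisor $S$. Let $\mathcal L$ have a possibly singular metric whose curvature dominates that of $A$. Then every $L^2$ section $u$ of $K_S+\mathcal L$ extends to a section $U$ of $K_Z+A+\mathcal L$ with $U|_S=ds\wedge u$ and $\|U\|\le C\|u\|$, where $C$ is universal.

**Lemma 2.3.** *For every $a\ge1$ there is a rational $a$-canonical form $\rho\neq0$ with $H^0(aK)/\rho\subset L(a)$.*

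*Proof.* Pass to a model on which $|r_0K|$ and $|aK|$ have free moving parts $A$ and $M$. Let $B_j$ be the fixed part of $|jK|$. Let $\psi$ be the morphism to $\mathbb P^n$ given by general sections of $A$, and let $R\sim K+(n+1)A$ be its ramification divisor. Give $A$ the Fubini–Study metric. Give $\mathcal L=K$ the metric with weight $\frac1a\log\sum|\sigma_j|^2$, where $(\sigma_j)$ is a basis of $H^0(aK)$.

Take a general point $p$ and a general linear flag through $\psi(p)$, cut out by orthonormal linear forms. The preimages of its members are smooth. On the fibre of $\psi$ through $p$, take a section of $\mathcal L+A$ with norm one at $p$ and value zero elsewhere. Extend it $n$ times along the flag. The resulting section of $2K+(n+1)A$ has norm bounded independently of $p$. Hence a basis $(u_j)$ of $H^0(2K+(n+1)A)$ satisfies, in smooth metrics,
$$\sum|u_j|^2\ge c\,|\operatorname{Jac}\psi|^2\Big(\sum|\sigma_j|^2\Big)^{1/a}$$
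for some $c>0$. This holds on a dense set, and so everywhere.

The fixed part of $|2K+(n+1)A|$ is therefore at most $R+B_a/a$. Thus $B_r\le R+B_a/a+(n+1)B_{r_0}$, and
$$aH-M\sim aR+B_a+a(n+1)B_{r_0}-aB_r\ge0 .$$
Multiplication by a section of $aH-M$ gives the inclusion. ∎

From now on, a number is *bounded* if it has a bound depending only on $n$ and on previously fixed parameters, and **not on $X$**. The letter $C$ denotes such bounds.

- A subspace $V\subset F$ is bounded if $V\subset f^{-1}L(a)$ with $0\ne f\in L(a)$ and $a$ bounded.
- A function or a chart is bounded if its span is.
- A family of charts is bounded if it has boundedly many members, all bounded.

Bounded spaces have dimension at most $Cd$, since $\dim L(a)\le a^nd+n$. Their poles are dominated by a member of $|aH|$ with $a$ bounded. Sums and products of bounded spaces are bounded, as are inverses of bounded functions.

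For $0\neq V\subset F$ of finite dimension, put $N_V=-\min_{0\ne f\in V}\operatorname{div}f$. On a sufficiently high model, $V$ generates $\mathcal O(N_V)$. If $V\subset f^{-1}L(a)$, then $aH-N_V$ is linearly equivalent to an effective divisor, and so is $rK-H$. Also, if $1,f_1,\dots,f_n\in V$, then $df_1\wedge\dots\wedge df_n\in H^0(K+(n+1)N_V)$. Lemma 2.3 therefore gives two rules, which we use freely.

1. Let $s\ge0$ be bounded, and let $N$ be a sum of boundedly many $N_V$ with $V$ bounded. Then $W=H^0(sK+N)$ has dimension at most $Cd$. The spaces $W/\tau$, for $0\ne\tau\in W$, and $W/(dw)^s$, for a bounded chart $w$, are bounded.
2. If $V$ and $w$ are bounded, so is $\partial V/\partial w_i$. Indeed, these derivatives are ratios of Jacobians.

**Lemma 2.4.** *There is a bounded $b_0\geq1$ such that $\dim L(a)\ge d\binom{a-b_0+n}{n}$ for all $a\ge b_0$.*

*Proof.* The spaces $H^0(K+jH)$, $j\ge0$, together span the rational $n$-forms over $\mathbb C(x)$. By Lemma 2.1, applied to the sections $1,x_1,\dots,x_n$, the space $H^0(K+(n+1)H)$ already does so. By rule 1, some $L(b_0)$ contains a basis of $F/\mathbb C(x)$. Multiply this basis by the monomials in $x$ of degree at most $a-b_0$. ∎

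## 3. Logarithmic charts with small poles

For a prime divisor $E\subset X$ and a chart $w$, put
$$\gamma_E(w)=\frac1r\operatorname{ord}_E\frac{\sigma}{(d\log w)^r}.$$
Put $g=\sigma/(dx)^r$. The next lemma provides an element of bounded degree that plays the role of the Noether different.

**Lemma 3.1.** *There are a bounded space $T\subset F$ containing $1,x_1,\dots,x_n,g$, and tensors $\Phi=\sum a_j\otimes b_j$ and $\Psi_1,\dots,\Psi_n$ in $T\otimes_{\mathbb C}T$, such that*
$$(g\otimes1-1\otimes g)\,\Phi=\sum_i(x_i\otimes1-1\otimes x_i)\,\Psi_i. \tag{1}$$
*Moreover, the traces $P_j(x)=\operatorname{Tr}_{F/\mathbb C(x)}a_j$ are polynomials of bounded degree, and*
$$J:=\sum a_jb_j=\sum P_j(x)\,b_j\ne0. \tag{2}$$

*Proof.* Take a model $X'$ on which $g$ is a morphism to $\mathbb P^1$, with polar divisor $G$. On $X'\times X'$, let $\tilde H$ and $\tilde G$ be the sums of the two pullbacks of $H$ and of $G$. Put $\delta_i=x_i\otimes1-1\otimes x_i\in H^0(\tilde H)$.

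Resolve the base ideal of the $\delta_i$ by $Z\to X'\times X'$, so that they generate $\mathcal O(M)$ with $M\le\tilde H$. The $\delta_i$ generate the ideal of the diagonal at its generic point. So we may assume that $Z$ is the blow-up of the diagonal over that point, and that the corresponding exceptional divisor $E_0$ is smooth. Then $\operatorname{ord}_{E_0}M=-1$.

For $t\ge1$, KV shows that
$$H^0(K_Z+E_0+nM+t\tilde H)\longrightarrow H^0(K_{E_0}+nM+t\tilde H)$$
is surjective. On the general fibre $\mathbb P^{n-1}$ of $E_0$ over the diagonal, $M$ restricts to $\mathcal O(1)$. Hence $nM+t\tilde H$ is nef and big on $E_0$, and the dimension of the target is a polynomial in $t\ge 1$ of degree less than $2n$. This polynomial is nonzero, because $K_{E_0}+nM$ is trivial on the general fibre and $\tilde H$ is big on the diagonal.

So for some $t\le2n$ there is a section with nonzero restriction to $E_0$. Write it as $\Phi\cdot dx\boxtimes dx$. Both this form and $dx\boxtimes dx$ have order $n-1$ along $E_0$. Therefore $\Phi$ has nonzero restriction $J$ to the diagonal. By the Künneth formula we may take $a_j,b_j\in H^0(K+3nH)/dx$. The trace of $a_j\,dx$ is a section of $K_{\mathbb P^n}(3n)$, so $P_j$ is a polynomial of bounded degree.

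Let $u\in L(1)+\mathbb Cg$. Since $u\otimes1-1\otimes u$ vanishes on $E_0$,
$$(u\otimes1-1\otimes u)\,\Phi\cdot dx\boxtimes dx\in H^0(K_Z+nM+t\tilde H+\tilde G).$$
Lemma 2.1 gives $(u\otimes1-1\otimes u)\Phi=\sum\delta_i\Psi_i^u$, with $\Psi^u_i\in T\otimes T$ for $T=H^0(K+3nH+G)/dx$. This space is bounded and contains $1,x_i,g$. Taking $u=g$ gives (1).

Finally, $L(1)$ generates $F$. So the image of $\Phi$ in $F\otimes_{\mathbb C(x)}F$ is killed by the diagonal ideal, and equals $1\otimes J$ times the diagonal idempotent. Applying $\operatorname{Tr}\otimes1$ gives (2). ∎

Fix $D\in|b_1H|$, with $b_1$ bounded in terms of $n$ alone, dominating the poles of $T$, $1/J$, $1/g$ and all $1/x_i$.

**Proposition 3.2.** *For every integer $\ell\ge1$ there is a bounded family of charts such that, for each prime divisor $E\subset X$, some member $w$ satisfies*
$$\gamma_E(w)\ge-\tfrac1\ell\operatorname{ord}_ED .$$

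*Proof.* Put $v=\operatorname{ord}_E$, $\delta=\operatorname{ord}_E D$ and $\eta=\delta/(2n\ell)$. We have $\gamma_E(x)\ge-(n+1)\delta$. So only the finitely many $E$ with $\delta>0$ need attention. For a chart $w$, put $\theta_i=w_i\,\partial/\partial w_i$. Fix a large integer $e=e(n,\ell)$, specified below. Call $w$ *stable at $E$* if
$$v(\theta^\alpha f)\ge-\delta-|\alpha|\eta\qquad\text{for all }f\in T,\ |\alpha|\le e .$$

*Step 1: an unstable chart can be improved.* Choose $f\in T$ general, so that it minimizes $\operatorname{ord}_E\theta^\alpha f$ for all components $E$ of $D$ and all $|\alpha|\le e$. The *successors* of $w$ are the charts obtained by replacing one $w_i$ by some $\theta^\beta f$ with $|\beta|<e$.

If $w$ is unstable at $E$, take a violation with $|\alpha|$ minimal. Then $\alpha\ne0$, and we get $f'=\theta^\beta f$ and $i$ with $v(\theta_if'/f')<-\eta$. The corresponding successor satisfies $d\log w'=(\theta_if'/f')\,d\log w$. Hence $\gamma_E(w')>\gamma_E(w)+\eta$.

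Start from $x$ and take all successors for $2n(n+1)\ell$ generations. This family is bounded. For each $E$, it contains a chart that is stable at $E$ or has $\gamma_E\ge0$. It remains to show that a stable chart with $\gamma_E(w)<0$ satisfies $\gamma_E(w)\ge-2n\eta$. We do this by a Newton approximation argument.

*Step 2: truncated Taylor series.* On $F(t_1,\dots,t_n)$ take the Gauss valuation $\nu$ extending $v$ with $\nu(t_i)=2\eta$. Extend it to an algebraic closure. For $f\in F$ put
$$\hat f=\sum_{|\alpha|\le e}\theta^\alpha f\;\frac{t^\alpha}{\alpha!}.$$
We always have $\nu(\hat f)\le v(f)$. For $f,f_1,\dots,f_s\in T$, stability and the Leibniz rule give
$$\nu(\hat f)\ge-\delta,\qquad \nu\big(\widehat{f_1\cdots f_s}-\hat f_1\cdots\hat f_s\big)\ge e\eta-s\delta. \tag{3}$$

Let $\Delta=\det(\partial\hat x_i/\partial t_j)$. Its constant term is $\Delta_0=dx/d\log w\neq0$. We have $r\gamma_E(w)=v(g)+rv(\Delta_0)<0$, and so
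$$\nu(\Delta)\le v(\Delta_0)\le\delta .$$
Since $\Delta\neq0$, the $\hat x_i$ are algebraically independent. Hence there are exactly $d$ embeddings $z:F\to\overline{F(t)}$ over $\mathbb C$ with $z(x_i)=\hat x_i$.

*Step 3: regular forms are bounded at each $z$.* The derivation $\partial=t_j\partial/\partial t_j$ satisfies $\nu(\partial f)\ge\nu(f)$ on $F(t)$. This persists in finite extensions. Indeed, $\nu$ is discrete on $F(t)$ with residue characteristic zero, so after completion it suffices to treat unramified extensions and roots of a uniformizer. In both cases the inequality follows by differentiating the defining equation.

Let $y_1,\dots,y_n$ be étale coordinates at the centre of $\nu\circ z$ on $X$. Then $\nu(\partial z(y_i)/\partial t_j)\ge-2\eta$. By the chain rule,
$$\nu(z(dy/dx))+\nu(\Delta)\ge-2n\eta.$$
One of $1,x_1,\dots,x_n$ generates $\mathcal O(H)$ at the centre. So every $\omega\in H^0(sK+aH)$ satisfies
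$$\nu\big(z(\omega/(dx)^s)\big)+s\,\nu(\Delta)\ge-2ns\eta-a\delta. \tag{4}$$
Apply (4) to $\sigma$:
$$\nu(z(g))+r\,\nu(\Delta)\ge-2nr\eta . \tag{5}$$
Since $g(dx)^r=\sigma$ is regular, $G\le\operatorname{div}((dx)^r)+r(n+1)H$. Hence $T\subset H^0((r+1)K+aH)/(dx)^{r+1}$ with $a=3n+r(n+1)$. By (4), $\nu(z(f))\ge-C\delta$ for all $f\in T$, with $C$ depending only on $n$.

*Step 4: some $z(g)$ is close to $\hat g$.* Put $c_z=\sum_jz(a_j)\hat b_j$. Then $\sum_zc_z=\sum_jP_j(\hat x)\hat b_j$. By (2) and (3), this sum differs from $\hat J$ by an element of valuation at least $e\eta-C\delta$. Since $\nu(\hat J)\le v(J)\le\delta$, for large $e$ some $z$ has $\nu(c_z)\le\delta$.

Apply the $\mathbb C$-linear map $a\otimes b\mapsto z(a)\hat b$ to (1). By (3) and Step 3,
$$\nu\big(c_z\,(z(g)-\hat g)\big)\ge e\eta-C\delta .$$
The constants depend only on $n$, and $\eta=\delta/(2n\ell)$. So we can fix $e=e(n,\ell)$ such that $\nu(z(g)-\hat g)>\delta\ge v(g)\ge\nu(\hat g)$. Then $\nu(z(g))\le v(g)$, and (5) gives
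$$r\gamma_E(w)=v(g)+rv(\Delta_0)\ge\nu(z(g))+r\nu(\Delta)\ge-2nr\eta.\qquad∎$$

## 4. Divisors of small multiplicity

Logarithmic jets have poles along $E$ unless all the $w_i$ are units there. This will cost one unit of $\gamma_E$. The cost is negligible when $\operatorname{ord}_ED$ is large. The next lemma handles the other divisors.

**Lemma 4.1.** *Let $w$ be a bounded chart and $M\ge1$ an integer. There are a bounded family of charts, called successors of $w$, and a divisor $Z_w\in|b_0H|$, with the following property. Let $E\subset X$ be a prime divisor along which $w$ is regular and $y=(dw)^r/\sigma$ vanishes. Then either $\operatorname{ord}_EZ_w\ge M$, or some successor $w'$ is regular along $E$ and satisfies $\operatorname{ord}_Edw'<\operatorname{ord}_Edw$.*

*Proof.* Let $S_0$ be the finite set of such divisors $E$, and put $\partial_i=\partial/\partial w_i$. If a finite-dimensional space is divided by a general one of its elements, the result is regular along every $E\in S_0$.

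*Step 1: auxiliary spaces.* For general $f_*\in L(b_0)$, put
$$V=L(b_0)/f_*,\qquad U=\sum_i\mathbb Cw_i+\sum_{|\alpha|<M}\partial^\alpha V .$$
The space $U$ contains $1$ and generates $F$. We work on a model on which the divisors $A,N,N'$ below are free. Put $A=N_U$ and $U'=H^0(K+(n+2)A)/\tau_0$, with $\tau_0$ general. Let $\mathcal N$ be the span of the functions
$$\frac{(f_0\,df_1\wedge\dots\wedge df_n)^r}{\sigma}=y\cdot\big(f_0\det(\partial_jf_i)\big)^r,\qquad f_0,\dots,f_n\in U'. \tag{6}$$
Put $N=N_{\mathcal N}$ and $N'=N_{\mathcal N+\mathbb C}=\max(N,0)$.

We claim that
$$(N'-N)\cdot A^{n-1}=0. \tag{7}$$
Let $E'$ be a prime divisor with $E'\cdot A^{n-1}>0$. By Lemma 2.2, some $n+1$ sections $\tau_0f_i$ of $K+(n+2)A$ have a Wronskian that does not vanish on $E'$. This Wronskian is $\tau_0^{n+1}\sum\pm f_i\bigwedge_{j\ne i}df_j$. So some form $f_i\bigwedge_{j\neq i}df_j$ has order at most $0$ along $E'$. As $\sigma$ is regular, some element of $\mathcal N$ has order at most $0$ along $E'$. Thus $E'$ is not a component of $N'-N$, which proves (7).

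Put $W=H^0(K+nN+(n+1)A)$ and $U''=W/\tau$, with $\tau\in W$ general. Here $W\ne0$, because $N$ is free and $H^0(K+(n+1)A)\ne0$ by the argument of Lemma 2.4. For $j\ge0$, Lemma 2.1 gives
$$\mathcal N\,U^jW=H^0\big(K+(n+1)N+(n+1+j)A\big).$$
This space and $U^j\tau$ both lie in $H^0(K+nN+N'+(n+1+j)A)$. By KV and (7), the codimension of $\mathcal NU^jW$ there is a polynomial in $j$ of degree at most $n-2$. Its values at $j=0,\dots,n-2$ lie in $[0,Cd]$. By interpolation,
$$\dim\frac{U^j}{U^j\cap\mathcal N\,U^jU''}\le Cd\,j^{n-2}\qquad(j\ge1), \tag{8}$$
with $C$ independent of $j$.

*Step 2: successors.* The bounded space $T'=V+U'+U''+\mathbb Cy$ is regular along every $E\in S_0$. Let $e$ be a large bounded integer, chosen below. Let $S\subset S_0$ consist of the divisors along which $\partial^\alpha T'$ is regular for all $|\alpha|\le M+e$.

Choose $f\in T'$ general. The successors of $w$ are the charts obtained by replacing one $w_i$ by some $\partial^\beta f$ with $|\beta|<M+e$. If $E\in S_0\setminus S$, then some such $f'=\partial^\beta f$ is regular along $E$ while some $\partial_if'$ has a pole. The corresponding successor has $dw'=\partial_if'\,dw$, as required.

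*Step 3: the set $S$ imposes few conditions.* Let $U_S\subset U$ be the subspace vanishing on all $E\in S$, and put $h=\dim U/U_S$. Choose points $p_1,\dots,p_h$ on $\bigcup_{E\in S}E$ such that evaluation $U\to\mathbb C^h$ is surjective. We may assume that $w$ and all $\partial^\alpha T'$, $|\alpha|\le M+e$, are regular at these points. The formula
$$\phi_i(f)=\sum_{|\alpha|<e}(\partial^\alpha f)(p_i)\,\frac{t^\alpha}{\alpha!}$$
defines a ring homomorphism from the algebra generated by $w$ and the $\partial^\alpha T'$, $|\alpha|\le M$, to $R=\mathbb C[t_1,\dots,t_n]/(t)^e$.

The map $(\phi_i):U^{2e}\to R^h$ is surjective. To see this, choose $\lambda_i\in U$ with $\lambda_i(p_j)=\delta_{ij}$, and multiply $\lambda_i^e$ by polynomials in $w$ of degree less than $e$.

By (6), $\phi_i$ sends $\mathcal NU^{2e}U''$ into $\phi_i(y)R$. Since $\phi_i(y)\in(t)$, we have $\dim\phi_i(y)R\le\dim\mathbb C[t]/(t)^{e-1}$. Therefore $\dim R/\phi_i(y)R\ge\binom{e+n-2}{n-1}$. Now (8) gives
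$$h\,\frac{e^{n-1}}{(n-1)!}\le Cd\,(2e)^{n-2}.$$
So a bounded choice of $e$ ensures $M^nh<d\le\dim V$.

Hence there is $0\ne f\in V$ such that $\partial^\alpha f\in U_S$ for all $|\alpha|<M$. Let $E\in S$. If a function $u$ vanishes on $E$ and all $\partial_iu$ have order at least $j$, then $du=\sum\partial_iu\,dw_i$ shows that $\operatorname{ord}_Eu\ge j+1$. By induction, $\operatorname{ord}_Ef\ge M$. Take $Z_w=\operatorname{div}(ff_*)+H$. ∎

For a chart $w$, put $u_E(w)=(\operatorname{ord}_Ew_i)_i\in\mathbb Z^n$. Let $\chi_E(w)=0$ if $u_E(w)=0$, and $\chi_E(w)=1$ otherwise.

**Proposition 4.2.** *Let $\varepsilon>0$. There are a bounded family $\mathcal W$ of charts, a bounded integer $j_0\geq1$, and an effective $\mathbb Q$-divisor $B$ with $j_0B\in|j_1H|$ and $j_1\le\varepsilon j_0$, such that for every prime divisor $E\subset X$ some $w\in\mathcal W$ satisfies*
$$\gamma_E(w)-\chi_E(w)\ge\operatorname{ord}_E\big(\tfrac1rH-B\big). \tag{9}$$

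*Proof.* For $E=H$, use general ratios of elements of $L(1)$. They are units and étale coordinates at the generic point of $H$, where $\sigma$ vanishes. For any other $E$ not contained in $D$, use $x$.

Fix an integer $\ell\ge4b_1/\varepsilon$. Include the charts of Proposition 3.2 in $\mathcal W$, and include $\frac2\ell D$ as a summand of $B$. This gives (9) for the remaining $E$ with $\operatorname{ord}_ED\ge\ell$.

Suppose $0<\operatorname{ord}_ED<\ell$. One of the $2^n$ charts $(x_1^{\pm1},\dots,x_n^{\pm1})$ is regular along $E$. For that chart, $\operatorname{ord}_E((dw)^r/\sigma)<I:=(2nr+1)\ell$.

Starting from these $2^n$ charts, take successors in the sense of Lemma 4.1 for $I$ generations. In generation $i$, use a bounded $M_i$ so large that $b_0/M_i$, multiplied by the number of charts in that generation, is at most $\varepsilon/(2I)$. Add all the divisors $Z_w/M_i$ to $B$. Then $B$ has the stated form.

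Follow the successors given by Lemma 4.1 for our divisor $E$. There are two possible outcomes.

- We reach a chart with $\operatorname{ord}_E(Z_w/M_i)\ge1$. Then the chart of Proposition 3.2 satisfies (9).
- We reach a chart $w$ such that $w$ and $\sigma/(dw)^r$ are regular along $E$. For general $c\in\mathbb C^n$, the translate $w+c$ then has $\chi_E=0$ and $\gamma_E\ge0$.

Adding one general translate of each of these charts to $\mathcal W$ completes the proof. ∎

## 5. Logarithmic jet differentials

Let $\mathcal M$ be the set of monomials of weight $m$ in variables $\zeta_{ij}$ of weight $j$, where $1\le i\le n$ and $1\le j\le k$. Let $P$ be their complex span, and put $p=|\mathcal M|$. For a chart $w$ and $Q\in P$, define $Q(w)$ by substituting $(\log w_i)^{(j)}$ for $\zeta_{ij}$. The $\mu(w)$, $\mu\in\mathcal M$, form an $F$-basis of the rational sections of $E^{GG}_{k,m}$.

Fix a positive multiple $q_0$ of $r$, to be specified in §6. Put $h_k=1+\frac12+\dots+\frac1k$. Let $q$ be the least multiple of $q_0$ with $q\ge mh_k/(nk)$. Let $\deg_i\mu$ be the degree of $\mu$ in $\zeta_{i1},\dots,\zeta_{ik}$. Put
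$$Z(\mu)=|\deg_1\mu-q|,\qquad \beta=\Big(\frac1p\sum_{\mu\in\mathcal M}\big(Z(\mu)/q\big)^{n+1}\Big)^{1/(n+1)} .$$
These quantities do not involve $X$.

**Lemma 5.1.** $\lim_{k\to\infty}\limsup_{m\to\infty}\beta=0$.

*Proof.* Let $a_{ij}$ be the exponents of $\mu$. As $m\to\infty$, the points $(ja_{ij}/m)$ become equidistributed in the standard simplex. So $\deg_1\mu/q$ converges in law, with all moments, to
$$\Big(\frac1{h_k}\sum_j\frac{e_{1j}}j\Big)\cdot\frac{nk}{\sum_{i,j}e_{ij}},$$
where the $e_{ij}$ are independent exponential variables of mean $1$.

The sum $\sum_je_{1j}/j$ has mean $h_k$, and each of its higher cumulants is bounded in $k$. Since $h_k\to\infty$, the first factor tends to $1$ in every $L^s$, $s<\infty$. The $s$-th moment of the second factor is $(nk)^s\Gamma(nk-s)/\Gamma(nk)$, which tends to $1$. So that factor also tends to $1$ in every $L^s$, and Hölder's inequality concludes. ∎

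For a prime divisor $E$, let $O$ be the strict henselization of $\mathcal O_{X,E}$, with valuation $v$ and uniformizer $\pi$. Units of $O$ have roots of all orders. Passing to $O$ changes neither orders of jet differentials nor lengths.

We will use one elementary fact repeatedly: the expressions $y^{(j)}/y$, $j\le k$, generate the same graded $\mathbb C$-algebra as the $(\log y)^{(j)}$, $j\le k$. We write $|u|$ for the $\ell^1$-norm.

**Lemma 5.2.** *Let $\kappa>0$. There is a subspace $P'\subset P$ of codimension at most $C(\beta/\kappa)^{n+1}p$ such that, for all charts $w$, all prime divisors $E$ and all $Q\in P'$,*
$$\operatorname{ord}_EQ(w)\ge-q\,\chi_E(w)-\kappa q\,|u_E(w)| .$$

*Proof.* If $u_E(w)=0$, then $Q(w)$ is regular along $E$. For each $u\in\mathbb Z^n\setminus\{0\}$, fix a matrix $(c_{il})\in GL_n(\mathbb Q)$ sending $u$ to $(1,0,\dots,0)$. If $u_E(w)=u$, put
$$y_i=\pi^{\delta_{i1}}\prod_l(w_l/\pi^{u_l})^{c_{il}}\in O .$$
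Then $y_1$ is a uniformizer, the other $y_i$ are units, and $d\log y_i=\sum_lc_{il}\,d\log w_l$.

The monomials $\mu$ in the $y_i^{(j)}/y_i$ therefore correspond to a basis of $P$ that depends only on $u$. Each has a pole of order at most $\deg_1\mu$. Let $P_u$ be spanned by those with $\deg_1\mu\le q+\kappa q|u|$. By Markov's inequality, its codimension is at most $p\,(\beta/(\kappa|u|))^{n+1}$. Put $P'=\bigcap_uP_u$, and use $\sum_{u\ne0}|u|^{-n-1}<\infty$. ∎

For a chart $w$, put
$$G_w=\big(\sigma/(d\log w)^r\big)^{q/r},\qquad \Lambda_w=O\cdot G_wP(w).$$
To compare these lattices, put $\varphi(t)=\sum_\mu\max(Z(\mu)-t,0)$. For an integer $b\ge0$, call two $O$-lattices $\Lambda,\Lambda'$ *$b$-close* if
$$\operatorname{length}\frac{\Lambda}{\Lambda\cap\pi^{-bt}\Lambda'}\le b\,\varphi(t)\qquad\text{for all integers }t\ge0,$$
and the same holds with $\Lambda$ and $\Lambda'$ exchanged.

The condition weakens as $b$ grows, and $0$-close lattices are equal. By subadditivity of length, if $\Lambda,\Lambda'$ are $b$-close and $\Lambda',\Lambda''$ are $b'$-close, then $\Lambda,\Lambda''$ are $(b+b')$-close.

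**Lemma 5.3.** *There is a lattice $\Lambda_E$, independent of $w$, that is $b$-close to $\Lambda_w$ for*
$$b=4|u_E(w)|+3\operatorname{ord}_E(d\log w).$$

*Proof.* The argument is modelled on Néron's smoothening process. Let $y$ be a transcendence basis of $\operatorname{Frac}O$ over $\mathbb C$, and let $I\subset\{1,\dots,n\}$. Consider the weight $m$ monomials in the $y_i^{(j)}/y_i$ for $i\in I$ and the $y_i^{(j)}$ for $i\notin I$. Let $\Lambda(y,I)$ be their $O$-span, multiplied by $(\sigma/(dy)^r)^{q/r}\prod_{i\in I}y_i^q$. These lattices have three properties.

- Adding $i$ to $I$ multiplies the basis vector indexed by $\mu$ by $y_i^{\,q-\deg_i\mu}$. So the two lattices are $|v(y_i)|$-close. We call $|v(y_i)|$ the cost of this move or of its inverse.
- An invertible monomial substitution with rational exponents among the $y_i$, $i\in I$, does not change the lattice.
- If $y\in O^n$ and $I=\emptyset$, the lattice is unchanged when $y$ is replaced by other étale coordinates at the centre of $v$ on $\mathbb A^n_y$.

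For $y\in O^n$, put $\rho=v(dy)\ge0$. If $\rho=0$, then $\Lambda(y,\emptyset)$ is the lattice of regular jet differentials multiplied by $\pi^{qv(\sigma)/r}$. This is $\Lambda_E$.

Suppose $\rho>0$. By the third property, we may assume that $y_1,\dots,y_s$ are regular parameters at the centre and that the other $y_i$ have algebraically independent residues. Here $s\ge1$, because the residue field of $O$ has transcendence degree $n-1$.

If $c=v(y_1)\ge2$, replace $y_1$ by $y_1^{1/c}$, passing through $I=\{1\}$. This lowers $\rho$ by $c-1$ at cost $c+1$.

If $v(y_1)=1$, then $s\ge2$, since otherwise $\rho=0$. Put $c=v(y_2)$ and replace $y_2$ by $y_2/y_1^c$, passing through $I=\{1,2\}$. This lowers $\rho$ by $c$ at cost $c+2$.

In both cases the cost is at most three times the decrease of $\rho$. So $\Lambda(y,\emptyset)$ is $3\rho$-close to $\Lambda_E$.

Finally, choose signs so that $y_i=w_i^{\pm1}\in O$. Then $\Lambda_w=\Lambda(y,\{1,\dots,n\})$ is $|u_E(w)|$-close to $\Lambda(y,\emptyset)$, and $\rho=\operatorname{ord}_E(d\log w)+|u_E(w)|$. ∎

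Let $Y$ be the normalization of the image of $X$ under $|H|$. On $Y$, the divisor $H$ is ample and free, and $H^0(Y,aH)=L(a)$. The prime divisors of $Y$ are those of $X$ with $H^{n-1}\cdot E>0$.

**Lemma 5.4.** *Let $D'\in|bH|$ on $Y$, with $b\ge1$. Let $\mathcal F\subset\mathcal O_{D'}(cH)^{\oplus p}$ be coherent, with $c\ge0$. Then*
$$h^0(\mathcal F)\le(c+1)^{n-1}\sum_E\operatorname{length}(\mathcal F_E)\,(H^{n-1}\cdot E).$$

*Proof.* We use induction on the dimension, for any normal projective variety with an ample free divisor. The case of curves is clear.

In dimension at least $2$, the inverse of an ample line bundle on a normal projective variety has $H^1=0$ [Mum]. Hence $H^0(\mathcal O_{D'}(-H))=0$, and so $H^0(\mathcal F(-(c+1)H))=0$.

A general $Y_1\in|H|$ is normal and irreducible. The restriction $\mathcal F|_{Y_1}$ embeds in $\mathcal O_{D'\cap Y_1}(cH)^{\oplus p}$, and the sum on the right-hand side is the same for it. The restriction sequences give $h^0(\mathcal F)\le\sum_{i=0}^ch^0(\mathcal F|_{Y_1}(-iH))$. Apply the induction hypothesis. ∎

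Fix $\kappa\in(0,1)$ with $\kappa q_0\in\mathbb Z$, and put
$$a=\kappa q,\qquad V_w=G_w\cdot L(a)\cdot P(w).$$
Every $V_w$ has dimension $p\dim L(a)$.

**Proposition 5.5.** *Let $w$ be a bounded chart. If $\beta\le1$ and $a\ge2b_0$, then $V_w\cap V_x$ has codimension at most $C\beta\dim V_x$ in $V_x$. The constant $C$ may depend on $\kappa$, but not on $X$, $k$ or $m$.*

*Proof.* Let $E$ be a prime divisor of $Y$. By Lemma 2.2, some $\tau\in H^0(K+(n+2)H)$ has $\operatorname{ord}_E\tau\le0$ as a rational form. So $\operatorname{ord}_E(d\log w)$ is at most the pole order of the bounded space $H^0(K+(n+2)H)/d\log w$. The same holds for $x$.

By Lemma 5.3, there is therefore $D'\in|bH|$ on $Y$, with $b$ bounded, such that $\Lambda_w$ and $\Lambda_x$ are $\delta_E$-close at every prime divisor $E$ of $Y$, where $\delta_E=\operatorname{ord}_ED'$. Put
$$\lambda_j=\sum_E(H^{n-1}\cdot E)\,\operatorname{length}\frac{\Lambda_w}{\Lambda_w\cap\pi^{-j\delta_E}\Lambda_x}.$$
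Then $\lambda_j\le bd\,\varphi(j)$, and $\varphi(j)=0$ for large $j$.

Let $V^j\subset V_w$ consist of the elements whose coordinates in the basis $G_x\mu(x)$ are sections of $\mathcal O_Y(aH+jD')$. Since $Y$ is normal, this condition can be checked on its prime divisors. Thus $V^0=V_w\cap V_x$, and $V^j=V_w$ for large $j$.

The quotient $V^{j+1}/V^j$ embeds in $H^0(\mathcal O_{D'}(aH+(j+1)D'))^{\oplus p}$. At $E$, the subsheaf it generates has length at most that of
$$\frac{\Lambda_w\cap\pi^{-(j+1)\delta_E}\Lambda_x}{\Lambda_w\cap\pi^{-j\delta_E}\Lambda_x}.$$
Lemma 5.4 gives $\dim V^{j+1}/V^j\le(\lambda_j-\lambda_{j+1})c_j$, where $c_j=(a+(j+1)b+1)^{n-1}$. The $c_j$ increase, so summation by parts gives
$$\dim V_w/V^0\le bd\sum_j\big(\varphi(j)-\varphi(j+1)\big)c_j\le bd\sum_\mu Z(\mu)\big(a+bZ(\mu)+1\big)^{n-1}.$$
By Hölder's inequality this is at most $C\beta\,d\,p\,q^n$. By Lemma 2.4, $\dim V_x\ge d\,p\,(\kappa q/2)^n/n!$. Since $\dim V_w=\dim V_x$, the claim follows. ∎

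## 6. Proof of the theorem

**Part (a).** Apply Proposition 4.2 with $\varepsilon=1/(4r)$. Choose $D''\in|b_2H|$, with $b_2$ depending only on $n$, such that $\operatorname{ord}_ED''\ge|u_E(w)|$ for all $E$ and all $w\in\mathcal W$. Put
$$\kappa=\frac1{4r(1+b_2)}.$$
Since $j_0$ is bounded, we can choose $q_0$, depending only on $n$, divisible by $j_0$ and by $1/\kappa$. None of these choices involves $k$ or $m$.

Put $V'_w=G_w\cdot L(a)\cdot P'(w)\subset V_w$. Suppose $\beta\le1$ and $a\ge2b_0$. By Lemma 5.2 and Proposition 5.5, the subspace
$$V_x\cap\bigcap_{w\in\mathcal W}V'_w$$
has codimension at most $C\beta\dim V_x$ in $V_x$, where $C$ now depends only on $n$. By Lemma 5.1, there are $k_0(n)$ and $m_0(n,k)$ such that $\beta\le1$, $C\beta<1$ and $a\ge2b_0$ whenever $k\ge k_0$ and $m\ge m_0$. The intersection then contains an element $s\ne0$.

Let $E$ be any prime divisor of $X$, and choose $w\in\mathcal W$ satisfying (9). Since $s\in V_w'$,
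$$
\begin{aligned}
\operatorname{ord}_Es&\ge q\gamma_E(w)-\kappa q\operatorname{ord}_EH-q\chi_E(w)-\kappa q|u_E(w)|\\
&\ge q\operatorname{ord}_E\Big(\big(\tfrac1r-\kappa\big)H-B-\kappa D''\Big).
\end{aligned}
$$
The divisor $q\big((\frac1r-\kappa)H-B-\kappa D''\big)$ is integral. It is linearly equivalent to $tH$ with
$$t\ge q\Big(\frac1r-\frac1{4r}-\frac1{4r}\Big)=\frac q{2r}\ge\frac{m\log k}{2rnk}.$$
Since $E^{GG}_{k,m}$ is locally free, $s$ gives a nonzero section of $E^{GG}_{k,m}(-tH)$. This proves (a).

**Part (b).** Take $m=m_0$. We pass to invariant differentials by the standard argument (compare [Dem12]). The finite-dimensional space $\bigoplus_{j\le m}H^0(E^{GG}_{k,j}(-H))$ is nonzero, because $t\ge1$. The unipotent group of $k$-jets of reparametrizations tangent to the identity acts on it, and so has a nonzero fixed subspace. This subspace is stable under homotheties, so it is graded. Hence there is
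$$0\ne s_1\in H^0(E_{k,m'}(-H))\qquad\text{with } 1\le m'\le m.$$
The weight $m'=0$ is excluded because $H^0(\mathcal O(-H))=0$.

Consider the invariant differentials of weight $2k-1$
$$f\cdot(x_1')^{2k-1}\quad(f\in L(1)),\qquad (x_1')^{2k-1}\frac{d^jx_i}{dx_1^j}\quad(2\le i\le n,\ 1\le j\le k).$$
Those of the second kind are polynomials in the derivatives of $x$. Since $x_i^{(j)}$ has poles at most $(j+1)H$, all of them have poles at most $(4k-1)H$. After multiplication by $s_1^{4k-1}$, they become global sections of $E_{k,m''}$, where $m''=(4k-1)m'+2k-1$.

The ratios of these sections generate $F$ and include all the $d^jx_i/dx_1^j$. So they generate $\mathbb C(X_k)$. Thus $|\mathcal O_{X_k}(m'')|$ is birational, and so are its positive multiples.

The integer $m_1=\big((4k-1)m_0+2k\big)!$ depends only on $n$ and $k$, and it is divisible by both $m'$ and $m''$. This proves (b). ∎
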